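\documentclass[a4paper,11pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{indentfirst}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}

\title{P\'olya's conjecture for simply connected planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove P\'olya's conjecture, for both Dirichlet and Neumann boundary conditions, on every simply connected planar domain of finite area. We attach to the boundary a unitary operator whose shape derivative is a superposition of rank one operators, like the matrix of derivatives of a multiple eigenvalue. The total rotation of its spectrum is exactly the Weyl term, while the turns around the circle detect the eigenvalues of the Laplacian. As a consequence we obtain the Dirichlet inequality for cylinders over such domains in every dimension, and the best linear lower bound for the eigenvalues of planar sets of given perimeter.
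\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be an open set of finite area and consider the two membrane problems
\[
\begin{cases} -\Delta u=\lambda u & \text{ in }\Omega\\ u=0 & \text{ on }\partial\Omega,\end{cases}
\qquad\qquad
\begin{cases} -\Delta u=\mu u & \text{ in }\Omega\\ \partial_n u=0 & \text{ on }\partial\Omega.\end{cases}
\]
We list their eigenvalues, with multiplicities, as
\[ 0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots,\qquad 0=\mu_0(\Omega)\le\mu_1(\Omega)\le\dots \]
If the Neumann spectrum is not discrete, $\mu_k(\Omega)$ stands for the min-max of the Rayleigh quotient over the subspaces of $H^1(\Omega)$ of dimension $k+1$. On regular domains both sequences behave like $4\pi k/|\Omega|$, by Weyl's law. In 1954 P\'olya \cite{polya54} conjectured that this asymptotic value always separates them:
\begin{equation}
\mu_k(\Omega)\le\frac{4\pi k}{|\Omega|}\le\lambda_k(\Omega)\qquad\text{for every }k\ge1.
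\label{polya}
\end{equation}

P\'olya \cite{polya61} proved \eqref{polya} for domains which tile the plane, under a restriction in the Neumann case which was removed by Kellner \cite{kellner}. For general domains the inequalities of Berezin \cite{berezin}, Li and Yau \cite{liyau} and Kr\"oger \cite{kroger} give \eqref{polya} up to a factor $2$. The cases $k=1,2$ follow from isoperimetric inequalities, see \cite{henrot,gnp,bucurhenrot}. Filonov, Levitin, Polterovich and Sher proved the conjecture for the disk and for circular sectors \cite{flps}, and its Dirichlet part for annuli \cite{flps-annuli}. Their proofs rely on separation of variables and on lattice point counting. Products are treated in \cite{laptev,hewang}, and a version with an $\varepsilon$-loss for large eigenvalues in \cite{jianglin}. We are not aware of an earlier proof of \eqref{polya} even for convex domains.

The conjecture is also one of the motivations for optimizing eigenvalues under an area constraint \cite{kl}. Colbois and El Soufi \cite{ces} showed that it is equivalent to Weyl's law for the optimal values. The corresponding questions for Riesz means of convex sets are reviewed by Frank and Larson \cite{franklarson}.

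In this paper we prove both inequalities for all simply connected domains, with no assumption on the boundary.

\medskip
{\bf Theorem \ref{main-dirichlet}} \emph{If $\Omega\subset\R^2$ is a simply connected domain of finite area, then $\lambda_k(\Omega)|\Omega|\ge4\pi k$ for every $k\ge1$.}

\medskip
{\bf Theorem \ref{main-neumann}} \emph{If $\Omega\subset\R^2$ is a simply connected domain of finite area, then $\mu_k(\Omega)|\Omega|\le4\pi k$ for every $k\ge1$.}
\medskip

Our construction has a feature in common with the treatment of multiple eigenvalues in Bogosel's work on the perimeter constraint \cite{bogosel}. When the boundary moves with velocity $V$, a cluster of Dirichlet eigenvalues is governed by the classical matrix
\begin{equation}
\Big(-\int_{\partial\Omega}\partial_nu_i\,\partial_nu_j\;V\cdot n\,d\sigma\Big)_{i,j},
\label{hadamard}
\end{equation}
see \cite[Theorem 2.5.8]{henrot}. In \cite[Lemma 5.2]{bogosel} this matrix is read as a superposition of rank one matrices, one for each boundary point, so that the sign of $V\cdot n$ controls its signature. We construct a single operator whose derivative has this structure and which accounts for all the eigenvalues below a given level. The gain is that its rank one pieces all have the same trace. The proof has four steps.

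\begin{enumerate}
\item Along a curve, the complex derivatives of a solution of the Helmholtz equation solve a doubly infinite system of differential equations. The Dirichlet condition cuts this system in two. Solving one half along $\partial\Omega$ defines a unitary operator $U$ on $\ell^2$.

\item When the domain grows, the eigenvalues of $U$ turn counterclockwise. At the energy $\lambda$ their total rotation is exactly $2\pi$ times the Weyl term $\lambda|\Omega|/4\pi$. This comes from the identity $\tr[S^*,S]=1$ for the unilateral shift, the simplest case of the trace formula of Helton and Howe \cite{heltonhowe}. To count rotations we use Krein's spectral shift function \cite{krein} and the averaging formula of Birman and Solomyak \cite{bs}.

\item Each time a Dirichlet eigenvalue of multiplicity $m$ reaches the level $\lambda$, the matrix \eqref{hadamard} forces $m$ eigenvalues of $U$ to complete a turn. This proves Theorem \ref{main-dirichlet}. The step is modelled on the inside-outside duality for the scattering matrix, due to Doron and Smilansky \cite{doron} and to Eckmann and Pillet \cite{eckmann}; see also \cite{kirsch}. The total scattering phase, however, agrees with the Weyl term only asymptotically.

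\item The Neumann condition cuts the system in another way, with the same total rotation. Now we need the converse statement, that a turn can begin only at a Neumann eigenvalue. We obtain it by compactness, using solutions for which half of the derivatives vanish at a point, as in Vekua's theory \cite{vekua}.
\end{enumerate}

We do not prove the conjecture for planar domains with holes. In higher dimensions we obtain only the cylinders of Corollary \ref{cylinders}.

\section{A unitary operator attached to a closed curve}
\label{holonomy}

We identify $\R^2$ with $\mathbb{C}$ and write $\partial=\frac12(\partial_x-i\partial_y)$, $\db=\frac12(\partial_x+i\partial_y)$. Functions are complex valued and scalar products are linear in the first argument. A \emph{smooth Jordan domain} is the interior $\Omega$ of a smooth simple closed curve, which is always oriented counterclockwise. On its boundary $dz=in\,d\sigma$, where $n$ is the outer normal. We will use the formulas
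\begin{equation}
\int_{\partial\Omega}\Phi\,dz=2i\int_\Omega\db\Phi,\qquad
\partial_n=n\partial+\bar n\db,\qquad
\nabla w\cdot\nabla\bar v=2\big(\partial w\,\overline{\partial v}+\db w\,\overline{\db v}\big).
\label{green}
\end{equation}

For $\kappa>0$ the Helmholtz equation $-\Delta w=4\kappa^2w$ reads $\partial\db w=-\kappa^2w$. Given $g\in L^2$ on the unit circle, set
\[ w_j(z)=\frac1{2\pi}\int_{|\zeta|=1}\zeta^j\,e^{\kappa(\zeta\bar z-\bar\zeta z)}g(\zeta)\,|d\zeta|,\qquad j\in\mathbb{Z}. \]
We call $w=w_0$ a \emph{wave} and denote by $\W_\kappa$ the space of waves. These are the usual Herglotz solutions of the Helmholtz equation. They are real analytic and $\W_\kappa$ is stable under conjugation. The exponential has modulus one, so by Parseval's identity $z\mapsto(w_j(z))_j$ is a smooth map into $\ell^2(\mathbb{Z})$. Its value at one point can be prescribed freely and determines $g$. We have $\db w_j=\kappa w_{j+1}$ and $\partial w_j=-\kappa w_{j-1}$. Hence, along a curve $\gamma$,
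\begin{equation}
\frac{d}{ds}\,w_j(\gamma)=\kappa\big(\bar\gamma'\,w_{j+1}(\gamma)-\gamma'\,w_{j-1}(\gamma)\big).
\label{chain}
\end{equation}

Let $\ell^2$ have the orthonormal basis $e_0,e_1,\dots$ and let $P_j$ be the orthogonal projection on $e_j$. We consider two shifts, $S$ for the Dirichlet problem and $R$ for the Neumann problem:
\[ Se_j=e_{j+1}\ \ (j\ge0),\qquad\qquad Re_0=\sqrt2\,e_1,\quad Re_j=e_{j+1}\ \ (j\ge1). \]
For $X\in\{S,R\}$ put $K=X^*X-XX^*$. Then
\[ K=P_0\ \text{ if }X=S,\qquad\qquad K=2P_0-P_1\ \text{ if }X=R, \]
and in both cases $\tr K=1$. For $b\in\mathbb{C}$ the operator $A(b)=\bar bX^*-bX$ is bounded and skew-adjoint, and
\begin{equation}
[A(b),A(c)]=2i\,\im(b\bar c)\,K.
\label{commutator}
\end{equation}

Given a smooth closed curve $\gamma:[0,1]\to\mathbb{C}$, let $T(s)$ be the unitary operators defined by
\[ T'=A(\gamma')T,\qquad T(0)=I. \]
We call $U=T(1)$ the \emph{$X$-holonomy} of $\gamma$. The next lemma is our way of testing $U$ on waves.

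\begin{lemma}
Let $\psi\in C^1([0,1];\ell^2)$ satisfy $\psi'=A(\gamma')\psi+F$ and $\psi(0)=\psi(1)=p$. Put $\|F\|_1=\int_0^1\|F\|\,ds$. Then
\begin{equation}
(U^*-I)p=\int_0^1T^*F\,ds,\qquad \|(U-I)p\|\le\|F\|_1,
\label{duhamel1}
\end{equation}
\begin{equation}
\im\langle Up,p\rangle\le-\im\int_0^1\langle F,\psi\rangle\,ds+\|F\|_1^2.
\label{duhamel2}
\end{equation}
\label{duhamel}
\end{lemma}

\emph{Proof:} The function $\phi=T^*\psi$ satisfies $\phi'=T^*F$, $\phi(0)=p$ and $\phi(1)=U^*p$. This gives \eqref{duhamel1}, and also $\|\phi(s)-p\|\le\|F\|_1$ for all $s$. Moreover
\[ \langle(U^*-I)p,p\rangle=\int_0^1\langle\phi',p\rangle\,ds=\int_0^1\langle F,\psi\rangle\,ds-\int_0^1\langle\phi',\phi-p\rangle\,ds. \]
The last integral has modulus at most $\|F\|_1^2$, and the imaginary part of the left hand side is $-\im\langle Up,p\rangle$. \hfill$\square$

\section{Boundary perturbations and the motion of the phases}
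\label{perturbations}

Let $\gamma(t,s)$ be smooth on $[0,t_1]\times[0,1]$. We suppose that $\gamma(0,\cdot)$ is constant and that, for $t>0$, $\gamma(t,\cdot)$ parametrizes the boundary of a smooth Jordan domain $\Omega_t$. The velocity $V=\partial_t\gamma$ satisfies
\[ V\cdot n\,d\sigma=\im\big(\partial_s\gamma\,\overline{\partial_t\gamma}\big)\,ds. \]
The following formula is the counterpart of \eqref{hadamard} for the holonomy.

\begin{prop}
Let $X\in\{S,R\}$. There are unitary operators $U(t)$, unitarily equivalent to the $X$-holonomies of the curves $\gamma(t,\cdot)$, such that
\begin{equation}
U(0)=I,\qquad U'(t)=iU(t)B(t),\qquad B(t)=2\int_{\partial\Omega_t}T^*KT\;V\cdot n\,d\sigma,
\label{variation}
\end{equation}
where $T=T(t,s)$ is unitary. The operators $B(t)$ are self-adjoint, depend continuously on $t$ in the trace norm, and
\begin{equation}
\int_0^t\tr B(t')\,dt'=2|\Omega_t|.
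\label{area}
\end{equation}
If $X=S$ and $V\cdot n\ge0$, then $B(t)\ge0$.
\label{prop-variation}
\end{prop}

\emph{Proof:} Write $A_s=A(\partial_s\gamma)$ and $A_t=A(\partial_t\gamma)$. Define $G(t)$ by $G'=A_t(t,0)G$, $G(0)=I$, and then $T(t,s)$ by $\partial_sT=A_sT$, $T(t,0)=G(t)$. The operator $U(t)=G(t)^*T(t,1)$ is the holonomy of $\gamma(t,\cdot)$ conjugated by $G(t)$.

Let $Y=T^*(\partial_tT-A_tT)$, so that $Y(t,0)=0$. Since $\partial_tA_s=\partial_sA_t$, formula \eqref{commutator} gives
\[ \partial_sY=T^*[A_s,A_t]T=2i\,\im\big(\partial_s\gamma\,\overline{\partial_t\gamma}\big)\,T^*KT. \]
Thus $Y(t,1)=iB(t)$. The curves are closed, so $A_t(t,1)=A_t(t,0)$ and
\[ U'=G^*\big(\partial_tT-A_tT\big)\big|_{s=1}=U\,Y(t,1)=iUB. \]
The operator $K$ has finite rank and $T$ is norm continuous, which gives the continuity of $B$. Finally $\tr B=2\int_{\partial\Omega_t}V\cdot n\,d\sigma=2\frac{d}{dt}|\Omega_t|$, and $K\ge0$ when $X=S$. \hfill$\square$

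\medskip
In particular $U(t)-I$ is of trace class, so $U(t)$ has an orthonormal basis of eigenvectors. We write the eigenvalues different from $1$ as $e^{i\theta_j(t)}$ with $\theta_j(t)\in(0,2\pi)$, and we call the $\theta_j(t)$ the \emph{phases}. They are always counted with multiplicity. Since $\sum_j\min(\theta_j,2\pi-\theta_j)<\infty$, we may define for $\alpha\in(0,2\pi)$
\begin{equation}
\nu(t,\alpha)=\frac{|\Omega_t|}{\pi}+\sum_j\Big(\mathbf{1}_{\{\theta_j(t)>\alpha\}}-\frac{\theta_j(t)}{2\pi}\Big),\qquad \nu(0,\alpha)=0.
\label{nu}
\end{equation}
One should think of $\nu(t,\alpha)$ as the net number of eigenvalues which have passed through $e^{i\alpha}$ up to the time $t$. We use only the following standard properties, whose proof is given in Appendix \ref{app-count}.

\begin{prop}
\begin{itemize}
\item[(a)] For $\alpha<\beta$, $\nu(t,\alpha)-\nu(t,\beta)$ is the number of phases of $U(t)$ in $(\alpha,\beta]$.
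\item[(b)] $\displaystyle\frac1{2\pi}\int_0^{2\pi}\nu(t,\alpha)\,d\alpha=\frac{|\Omega_t|}{\pi}$.
\item[(c)] If $\alpha$ is not a phase of $U(t_0)$, then $\nu(\cdot,\alpha)$ is constant near $t_0$.
\item[(d)] If $B(t)\ge0$ for all $t$, then $\nu(\cdot,\alpha)$ is non-decreasing for every $\alpha$.
\end{itemize}
\label{count}
\end{prop}

We now relate the phases to the Dirichlet spectrum.

\begin{lemma}
Let $X=S$ and suppose that $V\cdot n>0$ and $\overline{\Omega_t}\subset\Omega_{t'}$ for $0<t<t'$. Suppose that $4$ is a Dirichlet eigenvalue of $\Omega_\tau$ of multiplicity $m$, and let $\beta\in(\pi,2\pi)$. Then for all $t<\tau$ close enough to $\tau$ the operator $U(t)$ has at least $m$ phases in $(\beta,2\pi)$.
\label{crossing}
\end{lemma}

\emph{Proof:} Let $M=-\frac12\cot(\beta/2)>0$. For $\theta\in[0,2\pi)$ we have
\[ \sin\theta+M|e^{i\theta}-1|^2<0\quad\Longleftrightarrow\quad\theta\in(\beta,2\pi). \]
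Denote by $U$ the holonomy of $\gamma=\gamma(t,\cdot)$. By the min-max principle it is enough to find a subspace of $\ell^2$ of dimension $m$ on which the form $\im\langle Up,p\rangle+M\|(U-I)p\|^2$ is negative definite.

Let $w\in\W_1$, $\psi=(w_1,w_2,\dots)\circ\gamma$ and $p=\psi(0)$. By \eqref{chain}, Lemma \ref{duhamel} applies with $F=-\gamma'\,w(\gamma)\,e_0$. Since $w_1=\db w$, it gives
\begin{equation}
\im\langle Up,p\rangle+M\|(U-I)p\|^2\le Q_t(w),
\label{test}
\end{equation}
where
\[ Q_t(w)=\im\int_{\partial\Omega_t}w\,\overline{\db w}\,dz+(M+1)\Big(\int_{\partial\Omega_t}|w|\,d\sigma\Big)^2. \]

Let $E$ be the complex eigenspace of $\Omega_\tau$ for the eigenvalue $4$. Its elements are smooth up to the boundary, and $\db u=\frac12n\,\partial_nu$ on $\partial\Omega_\tau$. For $t=\tau-\delta$, Taylor's formula gives
\[ u(\gamma(t,s))=-\delta\,(V\cdot n)\,\partial_nu(\gamma(\tau,s))+O(\delta^2). \]
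Since $\overline{\db u}\,dz=\frac i2\,\overline{\partial_nu}\,d\sigma$ on $\partial\Omega_\tau$, we find, uniformly on the unit sphere of $E$,
\[ Q_t(u)=-\frac\delta2\int_{\partial\Omega_\tau}|\partial_nu|^2\;V\cdot n\,d\sigma+O(\delta^2). \]
The leading term is $\delta/2$ times the form of the matrix \eqref{hadamard}. It is negative definite. Indeed, if $\partial_nu=0$ on $\partial\Omega_\tau$, the extension of $u$ by zero solves the Helmholtz equation in the plane, so it is analytic and vanishes. Therefore $Q_t<0$ on the unit sphere of $E$ for all small $\delta>0$.

Fix such a $\delta$. The elements of $E$ solve the Helmholtz equation near $\overline{\Omega_t}$. By Lemma \ref{runge}(a) we can approximate a basis of $E$ by waves in $C^1(\overline{\Omega_t})$. As $Q_t$ is continuous on this space, we obtain a linear map $u\mapsto w$ from $E$ to $\W_1$ with $Q_t(w)<0$ whenever $u\ne0$. By \eqref{test} the linear map $u\mapsto p$ is injective and its range is the required subspace. \hfill$\square$

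\section{Main result}

\begin{thm}
If $\Omega\subset\R^2$ is a simply connected domain of finite area, then $\lambda_k(\Omega)|\Omega|\ge4\pi k$ for every $k\ge1$.
\label{main-dirichlet}
\end{thm}

\emph{Proof:} Let $f$ be a conformal map from the unit disk $\D$ onto $\Omega$. The domains $f(r\D)$ exhaust $\Omega$ as $r\to1$. Their areas converge to $|\Omega|$, and their Dirichlet eigenvalues converge to those of $\Omega$ because $C_c^\infty(\Omega)$ is dense in $H_0^1(\Omega)$. We may thus assume that $f$ is conformal on a neighborhood of $\overline\D$. After a dilation we may also assume that $\lambda_k(\Omega)=4$. We have to show that $|\Omega|\ge\pi k$.

We apply Section \ref{perturbations} with $X=S$ and $\gamma(t,s)=f(te^{2\pi is})$, $t\in[0,1]$. Then $\Omega_t=f(t\D)$ and $V\cdot n=|f'|>0$, so $B(t)\ge0$. Define
\[ \nu_-(t)=\inf_\alpha\nu(t,\alpha)=\lim_{\alpha\to2\pi}\nu(t,\alpha). \]
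By Proposition \ref{count}(d) this function is non-decreasing, and $\nu_-(0)=0$. By Proposition \ref{count}(a),
\begin{equation}
\nu(t,\beta)=\nu_-(t)+\#\{j:\theta_j(t)>\beta\}.
\label{nu-minus}
\end{equation}

Suppose that $4$ is an eigenvalue of $\Omega_\tau$ of multiplicity $m$, and let $t'<\tau$. For each $\beta\in(\pi,2\pi)$, Lemma \ref{crossing} provides $t\in(t',\tau)$ such that $U(t)$ has at least $m$ phases larger than $\beta$. Hence
\[ \nu(\tau,\beta)\ge\nu(t,\beta)\ge\nu_-(t)+m\ge\nu_-(t')+m. \]
Letting $\beta\to2\pi$ we obtain
\begin{equation}
\nu_-(\tau)\ge\nu_-(t')+m\qquad\text{for every }t'<\tau.
\label{jump}
\end{equation}

The numbers $\lambda_j(\Omega_t)$ are the Dirichlet eigenvalues of $\D$ with the weight $t^2|f'(tz)|^2$. They are therefore continuous in $t\in(0,1]$ and tend to infinity as $t\to0$. For each $j\le k$ we have $\lambda_j(\Omega_1)\le4$, so we can choose $\tau_j\in(0,1]$ with $\lambda_j(\Omega_{\tau_j})=4$. If a value $\tau$ occurs $m$ times among $\tau_1,\dots,\tau_k$, then $4$ has multiplicity at least $m$ in $\Omega_\tau$. Applying \eqref{jump} to the distinct values in increasing order, we get $\nu_-(1)\ge k$. Proposition \ref{count}(b) now gives
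\[ \frac{|\Omega|}{\pi}=\frac1{2\pi}\int_0^{2\pi}\nu(1,\alpha)\,d\alpha\ge\nu_-(1)\ge k. \]
\hfill$\square$

\begin{rem}
The mechanism can be seen explicitly on the disk of radius $\rho$. Let $a$ be a real number such that $J_a(2\rho)=0$. The recurrence for Bessel functions shows that
\[ \psi_j(s)=(-1)^jJ_{a+1+j}(2\rho)\,e^{2\pi i(a+1+j)s},\qquad j\ge0, \]
solves $\psi'=A(\gamma')\psi$ for $X=S$ and $\gamma(s)=\rho e^{2\pi is}$. Thus $e^{2\pi ia}$ is an eigenvalue of the holonomy. It equals $1$ when the order $a$ is an integer, and then $4$ is a Dirichlet eigenvalue of the disk.
\end{rem}

\begin{rem}
Simple connectedness is used twice: to grow the domain from a point through Jordan domains, and to approximate eigenfunctions by waves. Neither is possible in general when the domain has a hole.
\end{rem}

Theorem \ref{main-dirichlet} is equivalent to the bound $N_\Omega(\lambda)\le\lambda|\Omega|/4\pi$ for $\lambda\ge0$, where $N_\Omega(\lambda)=\#\{j:\lambda_j(\Omega)\le\lambda\}$. Counting functions add over components, so it holds for every open set of finite area whose components are simply connected. The first part of the next result follows by an argument of Laptev \cite{laptev}. The second part concerns the optimal values of the problem studied in \cite{bogosel}.

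\begin{cor}
\begin{itemize}
\item[(a)] Let $d\ge3$, let $\Omega\subset\R^2$ be a simply connected domain of finite area and let $\omega\subset\R^{d-2}$ be any open set of finite measure. Then $\Omega\times\omega$ satisfies P\'olya's inequality
\[ N_{\Omega\times\omega}(\lambda)\le(2\pi)^{-d}\,|\Omega\times\omega|\,\big|\{\xi\in\R^d:|\xi|^2\le\lambda\}\big|. \]
\item[(b)] Every bounded Lipschitz open set $\Omega\subset\R^2$, with or without holes, satisfies $\lambda_k(\Omega)\Per(\Omega)^2\ge16\pi^2k$. The constant is the best possible.
\end{itemize}
\label{cylinders}
\end{cor}

\emph{Proof:} (a) Separation of variables and Theorem \ref{main-dirichlet} give
\[ N_{\Omega\times\omega}(\lambda)=\sum_jN_\Omega(\lambda-\lambda_j(\omega))\le\frac{|\Omega|}{4\pi}\sum_j(\lambda-\lambda_j(\omega))_+. \]
Berezin's inequality \cite{berezin,laptev} bounds the last sum by $(2\pi)^{2-d}|\omega|\int_{\R^{d-2}}(\lambda-|\xi|^2)_+d\xi$. This integral, multiplied by $\pi$, is the volume of the ball of radius $\sqrt\lambda$ in $\R^d$.

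(b) Add to $\Omega$ the bounded components of its complement. This increases neither $\lambda_k$ nor the perimeter, and the components of the new set are simply connected. We conclude with Theorem \ref{main-dirichlet} and the isoperimetric inequality. Weyl's law for the disk shows that the constant cannot be improved. \hfill$\square$

\section{The Neumann eigenvalues}

Let $\Omega$ be a smooth Jordan domain whose boundary is parametrized by $\gamma$, with $\gamma(0)=0$. We apply Section \ref{perturbations} with $X=R$ to the dilated curves $\kappa\gamma$, so that $\kappa\ge0$ plays the role of $t$. The base point is fixed, hence $U(\kappa)$ is the $R$-holonomy of $\kappa\gamma$. We denote by $m(\kappa)\ge0$ the multiplicity of $4\kappa^2$ in the Neumann spectrum of $\Omega$. The operator $B$ no longer has a sign. What replaces monotonicity is a bound on the number of small phases.

\begin{lemma}
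For every $\kappa_0\ge0$ there is $\alpha>0$ such that, for all $\kappa\ge0$ close enough to $\kappa_0$, the operator $U(\kappa)$ has at most $m(\kappa_0)$ phases in $(0,\alpha]$.
\label{small-phases}
\end{lemma}

\emph{Proof:} We take $0<\kappa\le\kappa_0+1$, and the constants $C$ depend only on $\gamma$ and $\kappa_0$. We use the Hilbert norm
\[ \|w\|_*^2=\int_\Omega|w|^2+\int_{\partial\Omega}|w|^2\,d\sigma. \]
Sequences which converge weakly in $H^1(\Omega)$ converge strongly in this norm.

\smallskip
\emph{Step 1. An energy estimate.} To $p\in\ell^2$ we associate the wave $w\in\W_\kappa$ determined by
\[ w_j(0)=0\ \ (j<0),\qquad \sqrt2\,w_0(0)=p_0,\qquad w_j(0)=p_j\ \ (j\ge1). \]
The map $p\mapsto w|_\Omega$ is linear, and it is injective by analyticity. By \eqref{chain}, the function $\xi=(w_{-1},w_{-2},\dots)\circ\gamma$ satisfies
\[ \xi'=\kappa(\bar\gamma'S-\gamma'S^*)\xi+\kappa\bar\gamma'\,w(\gamma)\,e_0,\qquad\xi(0)=0. \]
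The operator in this equation is skew-adjoint and $\partial w=-\kappa w_{-1}$. Hence
\begin{equation}
|\partial w(\gamma(s))|\le\kappa^2\int_0^s|w(\gamma)|\,|\gamma'|.
\label{volterra}
\end{equation}

Next let $\psi=(\sqrt2\,w_0,w_1,w_2,\dots)\circ\gamma$, so that $\psi(0)=\psi(1)=p$. By \eqref{chain},
\[ \psi'=A(\kappa\gamma')\psi+F,\qquad F=\gamma'\big(\sqrt2\,\partial w(\gamma)\,e_0+\kappa\,w(\gamma)\,e_1\big). \]
From \eqref{volterra} we get $\|F\|_1\le C\kappa\|w\|_*$, and from \eqref{green}
\[ \int_0^1\langle F,\psi\rangle\,ds=\int_{\partial\Omega}\big(2\,\partial w\,\bar w+w\,\overline{\db w}\big)dz=2i\int_\Omega\big(2|\partial w|^2+|\db w|^2-3\kappa^2|w|^2\big). \]
Thus \eqref{duhamel2} yields
\begin{equation}
\im\langle U(\kappa)p,p\rangle+\int_\Omega|\nabla w|^2\le C\kappa^2\|w\|_*^2.
\label{garding}
\end{equation}

This settles the case $\kappa_0=0$, in which $m(\kappa_0)=1$. If $U(\kappa)$ has two phases in $(0,\pi]$, the span of the corresponding eigenvectors contains some $p\ne0$ with $\int_\Omega w=0$. The first term in \eqref{garding} is then non-negative, while $\|w\|_*^2\le C\int_\Omega|\nabla w|^2$ by the Poincar\'e and trace inequalities. This is impossible for small $\kappa$.

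\smallskip
\emph{Step 2. Passage to the limit.} Let $\kappa_0>0$, $m=m(\kappa_0)$, and suppose that the lemma is false. Then there are $\kappa_l\to\kappa_0$ such that $U_l=U(\kappa_l)$ has $m+1$ phases in $(0,1/l]$. Let $Z_l$ be the span of $m+1$ corresponding orthonormal eigenvectors. Since $|e^{i\theta}-1|^2=2\tan(\theta/2)\sin\theta$, we have
\[ \|(U_l-I)p\|^2\le2\tan\Big(\frac1{2l}\Big)\,\im\langle U_lp,p\rangle\qquad\text{for }p\in Z_l. \]
Together with \eqref{garding}, this shows that for $p\in Z_l$
\begin{equation}
\|w\|_{H^1(\Omega)}\le C\|w\|_*,\qquad\|(U_l-I)p\|\le Cl^{-1/2}\|w\|_*.
\label{bounds}
\end{equation}

Choose a basis of $Z_l$ whose waves $w^{l,0},\dots,w^{l,m}$ are orthonormal for $\|\cdot\|_*$. By \eqref{bounds} and \eqref{volterra}, along a subsequence
\[ w^{l,j}\rightharpoonup w^j\ \text{ in }H^1(\Omega),\qquad \partial w^{l,j}|_{\partial\Omega}\rightharpoonup q^j\ \text{ in }L^2(\partial\Omega). \]
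The $w^j$ are still orthonormal, so the pairs $(w^j,q^j)$ span a space $Z$ of dimension $m+1$. From now on we write $\kappa$ for $\kappa_0$. Let $(w,q)\in Z$. Passing to the limit in \eqref{volterra}, we find
\begin{equation}
|q(\gamma(s))|\le\kappa^2\int_0^s|w(\gamma)|\,|\gamma'|\qquad\text{for a.e. }s.
\label{lim1}
\end{equation}
Passing to the limit in \eqref{green} with $\Phi=\partial w^{l,j}\,\bar v$, we find
\begin{equation}
\int_{\partial\Omega}q\,\bar v\,dz=2i\int_\Omega\big(\partial w\,\overline{\partial v}-\kappa^2w\bar v\big)\qquad\text{for every }v\in C^\infty(\R^2).
\label{lim2}
\end{equation}
Finally, put $F=\gamma'(\sqrt2\,q(\gamma)e_0+\kappa w(\gamma)e_1)$. The operators $T(s)$ of the curves $\kappa_l\gamma$ converge to those of $\kappa\gamma$ in norm, uniformly in $s$. So \eqref{duhamel1} and \eqref{bounds} give $\int_0^1T^*F\,ds=0$. The function $\eta(s)=T(s)\int_0^sT^*F$ thus belongs to $H^1((0,1);\ell^2)$ and satisfies
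\begin{equation}
\eta'=A(\kappa\gamma')\eta+F,\qquad\eta(0)=\eta(1)=0.
\label{lim3}
\end{equation}
We regard its component $\eta_0$ as an element of $H^1(\partial\Omega)$ and define
\[ h=w|_{\partial\Omega}-\eta_0/\sqrt2\ \in H^{1/2}(\partial\Omega). \]
We will show that the linear map $(w,q)\mapsto h$ takes its values in a space of dimension at most $m$ and that it is injective. This contradicts $\dim Z=m+1$.

\smallskip
\emph{Step 3. The range.} Let $v\in\W_\kappa$ and $\phi=(v_0/\sqrt2,v_1,v_2,\dots)\circ\gamma$. By \eqref{chain} and \eqref{green},
\[ \phi'-A(\kappa\gamma')\phi=\frac1{\sqrt2}\big(\gamma'\,\partial v-\bar\gamma'\,\db v\big)e_0=\frac i{\sqrt2}\,\partial_nv\,|\gamma'|\,e_0. \]
We integrate the derivative of $\langle\eta,\phi\rangle$ and use \eqref{lim3}:
\[ 0=\int_{\partial\Omega}\big(q\,\bar v+w\,\overline{\db v}\big)dz-\frac i{\sqrt2}\int_{\partial\Omega}\eta_0\,\overline{\partial_nv}\,d\sigma. \]
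By \eqref{lim2} and \eqref{green} the first integral equals
\[ 2i\int_\Omega\big(\partial w\,\overline{\partial v}+\db w\,\overline{\db v}-2\kappa^2w\bar v\big)=i\int_\Omega\big(\nabla w\cdot\nabla\bar v-4\kappa^2w\bar v\big)=i\int_{\partial\Omega}w\,\overline{\partial_nv}\,d\sigma. \]
Hence $\int_{\partial\Omega}h\,\overline{\partial_nv}\,d\sigma=0$ for every $v\in\W_\kappa$. By Lemma \ref{runge}(b), $h$ is the trace of a solution of the Neumann problem with $\mu=4\kappa^2$. These solutions form a space of dimension $m$.

\smallskip
\emph{Step 4. Injectivity.} If $h=0$, the definition of $\eta$ and \eqref{lim1} give
\[ |w(\gamma(s))|\le\|\eta(s)\|\le\int_0^s\|F\|\le C\int_0^s|w(\gamma)|\qquad\text{for a.e. }s. \]
By Gronwall's lemma $w=0$ on $\partial\Omega$, and then $q=0$ by \eqref{lim1}. The extension of $w$ by zero belongs to $H^1(\R^2)$ and, by \eqref{lim2}, it solves $\partial\db w=-\kappa^2w$ in the plane. It is analytic and has compact support, so $w=0$. \hfill$\square$

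\begin{thm}
If $\Omega\subset\R^2$ is a simply connected domain of finite area, then $\mu_k(\Omega)|\Omega|\le4\pi k$ for every $k\ge1$.
\label{main-neumann}
\end{thm}

\emph{Proof:} By Lemma \ref{rough} it is enough to consider a smooth Jordan domain. Define $\nu_+(\kappa)=\sup_\alpha\nu(\kappa,\alpha)$. By Proposition \ref{count}(a),
\begin{equation}
\nu_+(\kappa)=\nu(\kappa,\alpha)+\#\{j:\theta_j(\kappa)\le\alpha\}.
\label{nu-plus}
\end{equation}
Fix $\kappa_0\ge0$ and take $\alpha$ as in Lemma \ref{small-phases}. After decreasing $\alpha$ we may assume that $U(\kappa_0)$ has no phase in $(0,\alpha]$. By Proposition \ref{count}(c) we then have $\nu(\kappa,\alpha)=\nu(\kappa_0,\alpha)=\nu_+(\kappa_0)$ for $\kappa$ near $\kappa_0$. For such $\kappa$, \eqref{nu-plus} gives
\[ \nu_+(\kappa_0)\le\nu_+(\kappa)\le\nu_+(\kappa_0)+m(\kappa_0). \]
Thus $\nu_+$ is locally constant outside the discrete set where $m>0$. At a point $\kappa_0$ of this set its right limit is at most $\nu_+(\kappa_0)+m(\kappa_0)$ and, if $\kappa_0>0$, its left limit is at least $\nu_+(\kappa_0)$. Since $\nu_+(0)=0$, we deduce that
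\[ \nu_+(\kappa)\le\sum_{0\le\kappa_0<\kappa}m(\kappa_0)=\#\{j\ge0:\mu_j(\Omega)<4\kappa^2\}. \]
On the other hand $\nu_+(\kappa)\ge\kappa^2|\Omega|/\pi$, by Proposition \ref{count}(b). For $4\kappa^2=\mu_k(\Omega)$ the two inequalities give $\mu_k(\Omega)|\Omega|/4\pi\le k$. \hfill$\square$

\appendix

\section{Counting the phases}
\label{app-count}

\emph{Proof of Proposition \ref{count}:} Part (a) is immediate from \eqref{nu}. For $\theta\in(0,2\pi)$ the function $\alpha\mapsto\mathbf 1_{\{\theta>\alpha\}}-\theta/2\pi$ has integral zero, and its $L^1$ norm is $\theta(2\pi-\theta)/\pi$. The series in \eqref{nu} therefore converges in $L^1(0,2\pi)$, and (b) follows.

Let $\chi\in C_c^\infty(0,2\pi)$ be real, with mean value $c$. The function $g(\theta)=\int_0^\theta\chi-c\theta$ is smooth on $\R/2\pi\mathbb{Z}$ and vanishes at $0$. Hence $g(\theta)=\sum_{l\in\mathbb{Z}}g_l(e^{il\theta}-1)$ with rapidly decreasing coefficients, and
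\[ \int_0^{2\pi}\chi(\alpha)\nu(t,\alpha)\,d\alpha=2c|\Omega_t|+\sum_jg(\theta_j(t))=2c|\Omega_t|+\sum_lg_l\tr\big(U(t)^l-I\big). \]
Here we used $\sum_j|e^{il\theta_j}-1|\le|l|\sum_j|e^{i\theta_j}-1|$ to exchange the sums. By \eqref{variation} the map $t\mapsto U(t)-I$ is $C^1$ in the trace norm, and $\frac d{dt}\tr(U^l-I)=il\tr(U^lB)$. So we may differentiate term by term. Using $g'=\chi-c$ and \eqref{area}, we obtain the averaging formula
\[ \frac d{dt}\int_0^{2\pi}\chi(\alpha)\nu(t,\alpha)\,d\alpha=\tr\big(\chi(U(t))B(t)\big), \]
where $\chi$ is regarded as a function on the unit circle.

If $\alpha$ is not a phase of $U(t_0)$, some open interval around $\alpha$ contains no phase of $U(t)$ for $t$ near $t_0$. By (a), $\nu(t,\cdot)$ is constant on this interval. If $\chi$ is supported there and has integral one, the formula reads $\frac d{dt}\nu(t,\alpha)=0$. This proves (c).

If $B\ge0$, the right hand side is non-negative for all $\chi\ge0$. Given $t<t'$, we thus have $\nu(t,\alpha)\le\nu(t',\alpha)$ for almost every $\alpha$. Both sides are right continuous in $\alpha$ by (a), which proves (d). \hfill$\square$

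\section{Approximation by waves}

The following is a form of the Runge property of Lax and Malgrange \cite{lax,malgrange}. We include the short proof.

\begin{lemma}
Let $\Omega$ be a smooth Jordan domain, $\kappa>0$ and $L=-\Delta-4\kappa^2$.
\begin{itemize}
\item[(a)] If $Lu=0$ in a neighborhood of $\overline\Omega$, then $u$ belongs to the closure of $\W_\kappa$ in $C^1(\overline\Omega)$.
\item[(b)] Let $h\in H^{1/2}(\partial\Omega)$ satisfy $\int_{\partial\Omega}h\,\overline{\partial_nv}\,d\sigma=0$ for all $v\in\W_\kappa$. Then $h$ is the trace of a weak solution $u\in H^1(\Omega)$ of $Lu=0$, $\partial_nu=0$.
\end{itemize}
\label{runge}
\end{lemma}

\emph{Proof:} Let $\Lambda$ be a distribution supported in $\overline\Omega$ which vanishes on $\W_\kappa$. We claim that $\Lambda=Ly$ for a distribution $y$ supported in $\overline\Omega$. Take $y=\Gamma*\Lambda$, where $\Gamma(z)=\frac i4H_0^{(1)}(2\kappa|z|)$ is a fundamental solution of $L$. For large $|z|$, Graf's addition theorem expands $\Gamma(z-\cdot)$ in a series of the functions $J_j(2\kappa r)e^{ij\varphi}$, which converges with all derivatives near $\overline\Omega$. These functions are waves, so $y(z)=0$ for large $|z|$. Since $y$ is analytic on the connected set $\R^2\setminus\overline\Omega$, the claim follows.

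(a) A continuous functional on $C^1(\overline\Omega)$ which vanishes on $\W_\kappa$ defines such a distribution $\Lambda$. Then $\Lambda(u)=y(Lu)=0$, and we conclude by the Hahn-Banach theorem.

(b) Let $\tilde h\in H^1(\Omega)$ have trace $h$, and put $\Lambda(v)=\int_\Omega(\nabla\tilde h\cdot\nabla v-4\kappa^2\tilde hv)$. By Green's formula $\Lambda$ vanishes on $\W_\kappa$, which is stable under conjugation. As $\Lambda\in H^{-1}(\R^2)$, the distribution $y$ belongs to $H^1(\R^2)$, hence to $H_0^1(\Omega)$. The identity $\Lambda=Ly$ says that $u=\tilde h-y$ is a weak solution of the Neumann problem. \hfill$\square$

\section{Neumann eigenvalues of rough domains}

\begin{lemma}
Let $f$ map $\D$ conformally onto a domain $\Omega$ of finite area, and let $\Omega_r=f(r\D)$. Then $\mu_k(\Omega)\le\liminf_{r\to1}\mu_k(\Omega_r)$ for every $k\ge1$.
\label{rough}
\end{lemma}

\emph{Proof:} We may assume that $\mu_k(\Omega)>0$, and we fix $0<\mu<\mu_k(\Omega)$. We transport functions from $\Omega$ and $\Omega_r$ to $\D$ by the maps $f(z)$ and $f(rz)$. The Dirichlet integral $\mathcal E(v)=\int|\nabla v|^2$ is unchanged. The $L^2$ norms become the weighted norms $\|\cdot\|_\rho$ and $\|\cdot\|_{\rho_r}$, with $\rho=|f'|^2$ and $\rho_r(z)=r^2\rho(rz)$.

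Let $\Pi$ be the spectral projection of the Neumann Laplacian of $\Omega$ for the interval $[0,\mu]$. Its rank is at most $k$, and
\begin{equation}
\mu\|v\|_\rho^2\le\mathcal E(v)+\mu\|\Pi v\|_\rho^2
\label{gap}
\end{equation}
whenever $\mathcal E(v)$ and $\|v\|_\rho$ are finite. In particular $0$ is an isolated simple eigenvalue, so the Poincar\'e inequality holds in $\Omega$. For $v\in C^1(\overline\D)$ it gives a constant $c$ with $\|v-c\|_\rho^2\le C\mathcal E(v)$. Restricting this inequality to $\frac12\D$, we see that $|c|\le C\|v\|_{H^1(\D)}$. By density, $\|v\|_\rho\le C\|v\|_{H^1(\D)}$ on $H^1(\D)$, and \eqref{gap} holds on this space.

Since $\rho$ is subharmonic, $\rho(rz)$ is at most the average of $\varphi\mapsto\rho(e^{i\varphi}z)$ against the Poisson kernel at $r$. Therefore
\[ \|v\|_{\rho_r}\le\sup_\varphi\|v(e^{i\varphi}\cdot)\|_\rho\le C\|v\|_{H^1(\D)}. \]
Let $y_r\rightharpoonup0$ in $H^1(\D)$ along a sequence $r\to1$. Arbitrary rotations of the $y_r$ also converge weakly to zero, and $\Pi$ has finite rank. So the last inequality and \eqref{gap} give
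\begin{equation}
\mu\|y_r\|_{\rho_r}^2\le\mathcal E(y_r)+o(1).
\label{null1}
\end{equation}
Moreover, for every fixed $v\in H^1(\D)$,
\begin{equation}
\|v+y_r\|_{\rho_r}^2=\|v\|_\rho^2+\|y_r\|_{\rho_r}^2+o(1).
\label{null2}
\end{equation}
For bounded $v$ this holds because $\rho_r\to\rho$ locally uniformly and in $L^1(\D)$, while $y_r\to0$ in $L^2(\D)$ and $\|y_r\|_{\rho_r}$ is bounded. The general case follows by density, as the norms $\|\cdot\|_{\rho_r}$ are uniformly controlled by that of $H^1(\D)$.

Take a sequence $r\to1$ along which $\mu_k(\Omega_r)$ has a finite limit. In the span of the first $k+1$ Neumann eigenfunctions of $\Omega_r$, transported to $\D$, choose $v_r$ with $\Pi v_r=0$ and $\|v_r\|_{\rho_r}=1$. Then $\mathcal E(v_r)\le\mu_k(\Omega_r)$. The weights $\rho_r$ are uniformly bounded below on $\frac12\D$, so the $v_r$ are bounded in $H^1(\D)$. Along a subsequence we have $v_r=v+y_r$, with $\Pi v=0$ and $y_r\rightharpoonup0$. By \eqref{null2}, \eqref{gap} and \eqref{null1},
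\[ \mu=\mu\|v\|_\rho^2+\mu\|y_r\|_{\rho_r}^2+o(1)\le\mathcal E(v)+\mathcal E(y_r)+o(1)=\mathcal E(v_r)+o(1)\le\mu_k(\Omega_r)+o(1). \]
Since $\mu<\mu_k(\Omega)$ was arbitrary, the lemma is proved. \hfill$\square$

\end{document}
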